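\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the existence and stability of solitary waves of the nonlinear Schr\"odinger equation escaping a potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing $L^2$ subcritical NLS equation with a decaying potential. For radial potentials, Naumkin and Rapha\"el constructed solutions made of one soliton leaving the well, and asked whether they are stable. We prove that those with positive escape speed are orbitally stable in $H^1$, in every dimension and for every subcritical power. We also extend the construction to nonradial wells of any depth and to any number of solitons. Stability follows from a monotonicity formula in which the solution itself selects the interfaces between the waves. For zero potential, this gives the $H^1$ stability of multi-solitons of the pure power equation under the Martel--Merle--Tsai condition on the speeds.
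\end{abstract}

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+V(x)u+|u|^{p-1}u=0,\qquad x\in\R^d,\quad d\ge1,\quad 1<p<1+\tfrac4d,
\end{equation}
with $V$ real and bounded. It is globally well posed in $H^1$, and uniqueness holds in $L^\infty_{\rm loc}(\R,H^1)$. The mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int|\nabla u|^2-V|u|^2-\tfrac2{p+1}|u|^{p+1}
\]
are conserved, and together they bound the $H^1$ norm \cite{Caz}. For $\omega>0$, let $Q_\omega$ be the positive radial $H^1$ solution of $\Delta Q-\omega Q+Q^p=0$, and put
\[
R[\omega,\chi,\beta,\gamma](x)=e^{i\gamma+i\beta\cdot(x-\chi)}Q_\omega(x-\chi).
\]
When $V=0$, the soliton $R[\omega,2\beta t,\beta,(\omega+|\beta|^2)t]$ solves \eqref{NLS}, and solutions converging to sums of solitons exist \cite{Merle,MM}. Martel, Merle and Tsai \cite{MMT} proved that such sums are stable in $H^1$ for $d\le3$, under a condition on the relative speeds. They also need the nonlinearity to be flat at zero, which excludes the powers in \eqref{NLS}. Asymptotic stability is known under spectral and flatness assumptions \cite{Per,RSS}, and the integrable case $d=1$, $p=3$ is treated in \cite{KT}.

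\subsection{Potential/soliton interaction}

In a slowly varying potential, a soliton follows Newton's law
\begin{equation}\label{newton}
\dot\chi=2\beta,\qquad\dot\beta=\nabla V(\chi)
\end{equation}
for long finite times \cite{FGJS}. Naumkin and Rapha\"el \cite{NR}, using the method of \cite{KMR}, constructed solutions that converge to one soliton leaving the well along a hyperbolic or parabolic trajectory. Their potentials are radial with monotone tails of a prescribed form, and they assume $\omega>\sup V$. Baker, Li and Murphy \cite{BLM} recently obtained a hyperbolic construction for the supercritical cubic equation in $\R^3$, with repulsive potentials decaying faster than any exponential.

The stability of the escaping solitons is the first open problem stated in \cite{NR}. Cuccagna and Maeda \cite{CM} proved asymptotic stability of a soliton interacting weakly with a potential in $\R^3$, under spectral assumptions and a Fermi golden rule. Caliaro and Noja \cite{CN} showed variationally that slow solitons on the line keep their shape in a repulsive potential. We know of no result answering the question of \cite{NR}, and our main purpose is to answer it in the hyperbolic regime.

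\subsection{Assumptions on the potential}

\begin{condition}\label{condV}
$V\in C^\infty(\R^d,\R)$, and for some $\rho>0$ and all multi-indices $\alpha$,
\begin{equation}\label{symbol}
|\partial^\alpha V(x)|\le C_\alpha\la x\ra^{-\rho-|\alpha|}.
\end{equation}
\end{condition}

All the potentials of \cite{NR} satisfy this condition. Their radial derivatives are eventually monotone and $O(r^{-\rho})$, so $\frac r2|V^{(k+1)}(r)|\le|V^{(k)}(r/2)|+|V^{(k)}(r)|$ for large $r$, and \eqref{symbol} follows by induction.

\begin{definition}
Let $\sigma=2/(2+\rho)$. A solution of \eqref{newton} is \emph{hyperbolic} if $\beta(t)$ has a nonzero limit as $t\to+\infty$. It is \emph{parabolic} if $\beta(t)\to0$, $|\chi(t)|\asymp t^\sigma$, and $t^2\nabla^2V(\chi(t))$ has a limit.
\end{definition}

Every escaping trajectory of positive energy $|\beta|^2-V(\chi)$ is hyperbolic. The outgoing radial motions of zero energy for $V=c\la x\ra^{-\rho}$, $c>0$, are parabolic. If $V=a(x/|x|)|x|^{-\rho}$ for large $|x|$, so are the outgoing zero energy motions along the rays where $a$ is positive and critical.

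For stability we need a condition on frequencies $\omega_1,\dots,\omega_K>0$ and vectors $\beta_1,\dots,\beta_K$. It treats the well as one more wave, at rest. Let $e_V=-\inf\operatorname{spec}(-\Delta-V)$, so that $0\le e_V\le\sup V$.

\begin{condition}\label{condS}
With $\beta_0=0$ and some $\omega_0>e_V$,
\[
|\omega_j-\omega_k|<|\beta_j-\beta_k|^2\qquad\text{for }0\le j<k\le K.
\]
If $V=0$, the index $0$ is omitted.
\end{condition}

For $K=1$ and $\beta_1\ne0$ this holds whenever $\omega_1+|\beta_1|^2>e_V$. It is therefore automatic in the setting of \cite{NR}.

\subsection{Statement of the result}

\begin{theorem}\label{T1}
Assume Condition \ref{condV}. Let $K\ge1$ and $\omega_1,\dots,\omega_K>0$. Let $(\chi_k^\infty,\beta_k^\infty)$ be hyperbolic or parabolic solutions of \eqref{newton} such that $|\chi_j^\infty-\chi_k^\infty|\ge t^\nu$ for $j\ne k$, large $t$ and some $\nu>0$.

(i) Existence. There are a solution $u^*\in C(\R,H^1)$ of \eqref{NLS} and phases $\gamma_k^*(t)$ such that
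\begin{equation}\label{asym}
\Big\|u^*(t)-\sum_{k=1}^KR[\omega_k,\chi_k^\infty(t),\beta_k^\infty(t),\gamma_k^*(t)]\Big\|_{H^1}=O(t^{-\sigma/2})\quad\text{as }t\to+\infty.
\end{equation}

(ii) Stability. Suppose that the trajectories are hyperbolic, and that the $\omega_k$ and $\beta_k=\lim\beta_k^\infty(t)$ satisfy Condition \ref{condS}. Let $u^*$ be any solution for which the norm in \eqref{asym} tends to zero. For every $\eta>0$ there are $\delta,T_0>0$ with the following property. If $u$ solves \eqref{NLS} and $\|u(0)-u^*(0)\|_{H^1}\le\delta$, then $\|u-u^*\|_{H^1}\le\eta$ on $[0,T_0]$, and there are $C^1$ functions $\chi_k,\gamma_k$ such that for all $t\ge T_0$
\[
\Big\|u(t)-\sum_{k=1}^KR[\omega_k,\chi_k(t),\beta_k,\gamma_k(t)]\Big\|_{H^1}+\sum_{k=1}^K|\dot\chi_k(t)-2\beta_k|\le\eta.
\]
\end{theorem}

Part (ii) follows from a quantitative statement that needs only one derivative of $V$.

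\begin{theorem}\label{T2}
Let $V\in C^1$ satisfy \eqref{symbol} for $|\alpha|\le1$, and assume Condition \ref{condS}. There are $\alpha_0,\kappa,T_1,C>0$ with the following property. Let $T_0\ge T_1$, and let $u$ solve \eqref{NLS} with
\[
\Big\|u(T_0)-\sum_{k=1}^KR[\omega_k,x_k,\beta_k,\gamma_k^0]\Big\|_{H^1}\le\alpha\le\alpha_0,\qquad|x_k-2\beta_kT_0|\le\alpha_0T_0.
\]
Then there are $C^1$ functions $\chi_k,\gamma_k$ such that $|\chi_k(T_0)-x_k|\le C\alpha$ and, for all $t\ge T_0$,
\[
\Big\|u(t)-\sum_{k=1}^KR[\omega_k,\chi_k(t),\beta_k,\gamma_k(t)]\Big\|_{H^1}+\sum_{k=1}^K|\dot\chi_k(t)-2\beta_k|\le C(\alpha+T_0^{-\kappa}).
\]
\end{theorem}

\noindent\emph{Comments on the result.}

\smallskip\noindent\emph{1. Comparison with \cite{NR}.} Every hyperbolic solution of \cite{NR} is stable, however small its speed. Part (i) removes the symmetry, the monotonicity and the restriction $\omega>\sup V$, and allows several solitons. In the parabolic case it places the soliton at $\chi^\infty(t)$, whereas \cite{NR} gives $|\chi|/|\chi^\infty|\to1$. The reference system of \cite{NR} uses an effective potential, and for power-like tails it reads $\dot\beta=\frac12\nabla V(\chi)$ as printed. The momentum identity requires the coefficient $1$, which we use.

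\smallskip\noindent\emph{2. The free equation.} For $V=0$, Condition \ref{condS} is the speed condition of \cite{MMT}. It holds, for example, for equal frequencies and any distinct velocities. Theorem \ref{T2} thus gives multi-soliton stability for all subcritical pure powers, all $d$ and all $K$, with no spectral assumption.

\smallskip\noindent\emph{3. What is not covered.} We do not revisit the zero energy motions for tails decaying faster than every power, which are treated in \cite{NR}. We prove nothing about trapped motions or the stability of parabolic ones, and we do not know whether Condition \ref{condS} is necessary.

\smallskip\noindent\emph{4. Overview of the proof.} As in \cite{MMT}, stability comes from a functional built from the energy and from localized masses and momenta. Its time derivative contains $\int|u|^{p+1}$ over the interfaces between the waves, with the wrong sign. A small soliton may sit on an interface, so for fixed cutoffs this term can be neither absorbed nor integrated in time.

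We let the interfaces depend on a parameter $b$ and maximize a penalized virial quantity over $b$. Taking a maximum preserves convexity in time, and the second order condition in $b$ forces the mass on the interfaces to be $O(t^{-1/2})$. An average over the penalty then makes the bad term integrable. Maxima of convex functions are used in a related spirit in linear $N$-body scattering by Graf \cite{Graf} and Derezi\'nski \cite{Der}. The averaging step is the contact set argument of Alexandrov, Bakelman and Pucci \cite{CC}.

For existence we follow \cite{KMR,NR} in building approximate solutions of high order, and \cite{Merle,MM} in arguing by compactness from backward estimates. These estimates use a quadratic form that is conserved by the linearized flow and equals the mass away from the soliton. It is the quasiparticle number of Bogoliubov theory \cite{Bog}. Since a real potential does not change the mass, the depth of the well plays no role.

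\smallskip
Section 2 constructs the approximate solutions. Section 3 derives Theorem \ref{T1} from a backward estimate, proved in Section 4, and from Theorem \ref{T2}, proved in Section 5. Section 5 is independent of Sections 2--4. Section 6 constructs the conserved form, and the Appendix proves a lemma used in Section 2.

\subsection*{Notations}

We write $\la g,h\ra=\Re\int g\bar h$, $\la x\ra=(1+|x|^2)^{1/2}$ and $p_1=\min(p,2)$. Operators are real-linear. Let $f(z)=|z|^{p-1}z$, with real differential $f'(z)$. For $Q=Q_\omega$ put $\tilde Q=\partial_\omega Q_\omega$ and
\[
Lg=-\Delta g+\omega g-f'(Q)g=L_+\Re g+iL_-\Im g.
\]
We use the following classical facts \cite{Caz,Kwong,Wei}. First, $Q\asymp\la y\ra^{-(d-1)/2}e^{-\sqrt\omega|y|}$ and $|\partial^\alpha Q|\le C_\alpha Q$. Next,
\begin{equation}\label{alg}
\ker L_+=\operatorname{span}\{\partial_jQ\},\quad\ker L_-=\R Q,\quad L_+\tilde Q=-Q,\quad L_-(yQ)=-2\nabla Q,\quad\la\tilde Q,Q\ra>0.
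\end{equation}
Finally,
\begin{equation}\label{coer}
\la Lg,g\ra\ge c\|g\|_{H^1}^2-C\big(\la g,Q\ra^2+|\la g,yQ\ra|^2+\la g,i\tilde Q\ra^2\big).
\end{equation}
Objects attached to the frequency $\omega_k$ carry the index $k$.

\section{Approximate solutions}

Let $S^a$ be the class of smooth functions of large $t$ with $g^{(k)}=O(t^{-a-k})$ for all $k$. Let $\Y$ be the class of smooth real functions with $|\partial^\alpha Y|\le C_\alpha\la y\ra^{m_\alpha}Q$ for all $\alpha$. Let $\Y^a$ consist of the finite sums of products $g(t)Y(y)$ with $g\in S^a$ real and $Y\in\Y$. A complex function has \emph{order} $a$ if its real part is in $\Y^a$ and its imaginary part is in $\Y^{a+1}$.

\begin{lemma}\label{tools}
(a) If $Y\in\Y$ is orthogonal to $\ker L_\pm$, the solution $g\perp\ker L_\pm$ of $L_\pm g=Y$ belongs to $\Y$.

(b) Let $A\in S^2$ be a matrix such that $t^2A(t)$ converges. If $0<a'<a$ and $g\in S^{a+2}$, then $\ddot\delta=A\delta+g$ has a solution $\delta\in S^{a'}$.
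\end{lemma}

\begin{proof} See the Appendix. \end{proof}

Given $\chi(t)$, $\gamma(t)$ and $P(t,y)$, put $\beta=\dot\chi/2$, $y=x-\chi$ and $U=e^{i\gamma+i\beta\cdot y}(Q+P)$. Then
\begin{equation}\label{frame}
i\partial_tU+\Delta U+VU+f(U)=e^{i\gamma+i\beta\cdot y}\big[(i\partial_t+\Delta-\omega+W)(Q+P)+f(Q+P)\big],
\end{equation}
where
\[
W=V(\chi+y)-V(\chi)-\dot\beta\cdot y-\theta,\qquad\theta=\dot\gamma-\omega-|\beta|^2-V(\chi).
\]

\begin{lemma}\label{approx}
Let $\omega>0$ and let $\chi^\infty$ be hyperbolic or parabolic. There is $C_*$ such that for every $N$ one can choose $\gamma$, a function $P$ of order $2$, and $\chi=\chi^\infty+\delta$ with $\delta\in S^{\sigma/2}$, so that for $t\ge t_N$
\begin{gather}
\|i\partial_tU+\Delta U+VU+f(U)\|_{L^2}\le t^{-N-3},\label{app1}\\
|f'(Q+P)-f'(Q)|\le C_*t^{-2},\qquad|W|\le C_*t^{-2}\la y\ra^{1+2/\sigma}.\label{app2}
\end{gather}
\end{lemma}

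\begin{proof}
\emph{Step 1. Truncation.} Let $s=1$ in the hyperbolic case and $s=\sigma$ in the parabolic case. Then $|\chi^\infty|\asymp t^s$ and $s(2+\rho)\ge2$. We have $\dot\chi^\infty=O(t^{s-1})$; in the parabolic case this follows by integrating \eqref{newton} from infinity. Differentiating \eqref{newton} gives $\chi^\infty\in S^{-s}$. By the chain rule and \eqref{symbol},
\begin{equation}\label{Vclass}
(\partial^\alpha V)(\chi^\infty+\delta)\in S^{2+\sigma(|\alpha|-2)}\qquad\text{for }|\alpha|\ge2,\ \delta\in S^{\sigma/2}.
\end{equation}
In both cases $t^2\nabla^2V(\chi^\infty)$ converges.

Fix $n\ge p$ with $\sigma n\ge N+4$. Put $b=\dot\beta-\nabla V(\chi)$ and
\[
W_n=\sum_{2\le|\alpha|\le n}\frac{\partial^\alpha V(\chi)}{\alpha!}y^\alpha-b\cdot y-\theta,\qquad f_n(Q+P)=\sum_{j+l\le n}c_{jl}Q^{p-j-l}P^j\bar P^l,
\]
where $c_{jl}\in\R$ are the Taylor coefficients of $f(1+z)$ in $(z,\bar z)$. Considering separately small and large values of $|y|/|\chi|$ and $|P/Q|$, we get
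\begin{equation}\label{trunc}
|W-W_n|\le C(|y|/|\chi|)^{n+1},\qquad|f(Q+P)-f_n(Q+P)|\le CQ^p|P/Q|^{n+1}.
\end{equation}
Let $\E$ be the bracket in \eqref{frame} with $W_n,f_n$ in place of $W,f$.

\emph{Step 2. Induction.} For $a\ge2$ write $\bar a=\max(a,2+\sigma)$. We say that $(\delta,\theta,P)$ has accuracy $a$ if
\[
\delta\in S^{\sigma/2},\quad\theta\in S^2,\quad b\in S^{2+\sigma},\quad P\text{ has order }2,\quad\E\text{ has order }a,\quad\la\E,\nabla Q\ra\in S^{\bar a}.
\]
The triple $(0,0,0)$ has accuracy $2$, by \eqref{Vclass} and because $y^\alpha Q$ is even for $|\alpha|=2$. Given a triple of accuracy $a$, we add a correction $(\delta',\theta',P')$ and obtain accuracy $\bar a+\sigma/2$.

Put $b'=-2\|Q\|_{L^2}^{-2}\la\E,\nabla Q\ra\in S^{\bar a}$. Then $\Re\E-b'\cdot yQ$ is orthogonal to $\nabla Q$, and Lemma \ref{tools}(a) gives $P^\sharp\in\Y^a$ with $L_+P^\sharp=\Re\E-b'\cdot yQ$. Define $\theta'\in S^a$ by integrating from infinity
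\[
\la\tilde Q,Q\ra\,\dot\theta'=-\la\Im\E+\partial_tP^\sharp,Q\ra\in S^{a+1},
\]
and put $P_1'=P^\sharp+\theta'\tilde Q$. Then $\Im\E+\partial_tP_1'$ is orthogonal to $Q$, so it equals $L_-P_2'$ for some $P_2'\in\Y^{a+1}$. The function $P'=P_1'+iP_2'$ has order $a$, and by \eqref{alg}
\begin{equation}\label{cancel}
\E+i\partial_tP'-LP'-(b'\cdot y+\theta')Q=-\partial_tP_2'\in\Y^{a+2}.
\end{equation}
By Lemma \ref{tools}(b), choose $\delta'\in S^{\bar a-2-\sigma/2}\subset S^{\sigma/2}$ with $\frac12\ddot\delta'=\nabla^2V(\chi^\infty)\delta'+b'$.

By \eqref{Vclass} and Taylor's formula, the quantities
\[
\nabla V(\chi+\delta')-\nabla V(\chi)-\nabla^2V(\chi^\infty)\delta',\qquad\partial^\alpha V(\chi+\delta')-\partial^\alpha V(\chi)\quad(|\alpha|\ge2)
\]
belong to $S^{\bar a+\sigma/2}$. Hence $b$ stays in $S^{2+\sigma}$, and $W_n$ changes by $-b'\cdot y-\theta'$ plus a real polynomial with coefficients in $S^{\bar a+\sigma/2}$.

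The new residual is therefore the sum of \eqref{cancel}, of an element of $\Y^{\bar a+\sigma/2}$, and of products. Each product contains a factor of order $a$, namely $P'$, $\bar P'$ or a coefficient of the change in $W_n$, and another factor of order $2$. Orders add under multiplication, and $Q^{p-j}Y_1\cdots Y_j\in\Y$ when $Y_1,\dots,Y_j\in\Y$. So the products have order $a+2\ge\bar a+\sigma/2$, which completes the induction.

\emph{Step 3. Conclusion.} We stop when $a\ge N+4$ and recover $\gamma$ from $\theta$. Then \eqref{app1} follows from \eqref{trunc}. Up to terms in $\Y^{2+\sigma}+i\Y^{2+\sigma}$ and $S^{2+\sigma}$, the final $P$ and $\theta$ are those produced in the first step by the terms $|\alpha|=2$. These do not depend on $N$. Since
\[
|f'(Q+P)-f'(Q)|\le CQ^{p-1}\big(|P/Q|+|P/Q|^{\max(1,p-1)}\big),
\]
the first bound in \eqref{app2} follows. The second follows from Taylor's formula when $|y|\le|\chi|/2$. Otherwise $|y|\ge ct^\sigma$, and it follows from $|W|\le C\la y\ra$.
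\end{proof}

\section{Proof of Theorem \ref{T1}}

Apply Lemma \ref{approx} to each trajectory. From now on put $U=\sum_kU_k$, and in this section and the next put $R_k=R[\omega_k,\chi_k(t),\beta_k(t),\gamma_k(t)]$ with the parameters of that lemma. The $U_k$ decay exponentially away from centres that are at least $t^\nu/2$ apart. Hence $\E_U=i\partial_tU+\Delta U+VU+f(U)$ satisfies, for large $t$,
\begin{equation}\label{U}
\|\E_U\|_{L^2}\le t^{-N-2},\qquad\Big\|f'(U)-\sum_kf'(R_k)\Big\|_{L^\infty}\le C_*t^{-2},
\end{equation}
with $C_*$ independent of $N$. Moreover $U$ is bounded in $H^2\cap L^\infty$.

\begin{lemma}\label{back}
For $N$ large there is $T_0$ such that, for every $T>T_0$, the solution of \eqref{NLS} with $u(T)=U(T)$ satisfies $\|u(t)-U(t)\|_{H^1}\le t^{-2}$ on $[T_0,T]$.
\end{lemma}

The proof is given in Section 4. Let $u_n$ be these solutions for a sequence $T=T_n\to\infty$. They are bounded in $L^\infty(\R,H^1)$, and $\partial_tu_n$ is bounded in $L^\infty(\R,H^{-1})$. By the Rellich and Ascoli theorems, a subsequence converges in $C_{\rm loc}(\R,L^2_{\rm loc})$, and weakly in $H^1$ at each time. The limit $u^*\in L^\infty(\R,H^1)$ solves \eqref{NLS}, so $u^*\in C(\R,H^1)$ by uniqueness. By lower semicontinuity, $\|u^*-U\|_{H^1}\le t^{-2}$ for $t\ge T_0$. Since $P_k$ has order $2$ and $\delta_k\in S^{\sigma/2}$, we obtain \eqref{asym}.

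For (ii), we have $\chi_k^\infty(t)/t\to2\beta_k$ and $\beta_k^\infty(t)\to\beta_k$. So for any $\alpha>0$ and all large $T_0$, the function $u^*(T_0)$ satisfies the hypothesis of Theorem \ref{T2} with $\alpha/2$ in place of $\alpha$. Choose $\alpha\le\alpha_0$ and $T_0$ so that also $C(\alpha+T_0^{-\kappa})\le\eta$. By continuity of the flow, $\|u-u^*\|_{H^1}\le\min(\eta,\alpha/2)$ on $[0,T_0]$ if $\delta$ is small. Theorem \ref{T2} then applies to $u$. \qed

\section{Backward estimates. Proof of Lemma \ref{back}}

Let $\Z=\{Q,\ i\partial_jQ,\ y_jQ,\ i\tilde Q:1\le j\le d\}$. By \eqref{alg},
\begin{equation}\label{jordan}
L(iZ)=0\ \text{ for }Z=Q,\ i\partial_jQ;\qquad L(iZ)=-2i\partial_jQ\ \text{ for }Z=y_jQ;\qquad L(iZ)=Q\ \text{ for }Z=i\tilde Q.
\end{equation}
The following lemma is proved in Section 6.

\begin{lemma}\label{number}
There are $\mu\in(0,\sqrt\omega)$ and a bounded symmetric operator $\K$ on $L^2$ such that:

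(a) $e^{\mu\la y\ra}\K e^{\mu\la y\ra}$ is bounded from $L^2$ to $H^1$;

(b) $\la\K g,iLg\ra=\la g,if'(Q)g\ra$ for $g\in H^1$;

(c) $\|g\|_{L^2}^2+\la\K g,g\ra\ge c\|g\|_{L^2}^2-C\sum_{Z\in\Z}\la g,Z\ra^2$.
\end{lemma}

In this section $c_*,C_*$ are independent of $N$, while $C$ may depend on $N$. No constant depends on $T$, and $T_0$ is chosen after $N$. Let $N(p_1-1)\ge3$ and $\e=u-U$. Assume that
\begin{equation}\label{boot}
\|\e(t)\|_{L^2}\le t^{-N}\qquad\text{on }[T^*,T]\subset[T_0,T].
\end{equation}

\subsection{Control of the nonlinear terms}

Put $\|g\|_X=\|g\|_{L^2}+\|g\|_{L^{p+1}}$. Since $\e$ is bounded in $H^1$, interpolation gives $\|\e\|_X\le Ct^{-N\vartheta}$ with $\vartheta=1-\frac{d(p-1)}{2(p+1)}>0$. Also
\[
|i\partial_t\e+\Delta\e|\le C|\e|+C|\e|^p+|\E_U|.
\]
The pair $(q,p+1)$ with $q=\frac{4(p+1)}{d(p-1)}>p+1$ is admissible. On $J=[t,t+1]\cap[T^*,T]$, the Strichartz estimates \cite{Caz} give
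\[
\|\e\|_{L^q(J,L^{p+1})}\le Ct^{-N}+C\sup_J\|\e\|_X^{p-1}\,\|\e\|_{L^q(J,L^{p+1})}.
\]
The last term is absorbed, and so
\begin{equation}\label{str}
\int_J\|\e\|_X^s\le Ct^{-Ns}\qquad\text{for }1\le s\le p+1.
\end{equation}

We now write $\partial_t\e=i\big(\Delta\e+V\e+\sum_kf'(R_k)\e+h\big)$. By \eqref{U} and the bound $|f(U+\e)-f(U)-f'(U)\e|\le C(|\e|^{p_1}+|\e|^p)$,
\begin{equation}\label{h}
|\la h,g\ra|\le\big(C_*t^{-N-2}+C\|\e\|_X^{p_1}\big)\|g\|_X.
\end{equation}
Put $\e_k(t,y)=e^{-i\gamma_k-i\beta_k\cdot y}\e(t,\chi_k+y)$. As in \eqref{frame}, $\partial_t\e_k=-iL_k\e_k+ih_k$, where $h_k$ is the sum of $W_k\e_k$ and of $h+\sum_{j\ne k}f'(R_j)\e$ written in the same frame. By \eqref{app2}, \eqref{h} and the separation of the centres,
\begin{equation}\label{hk}
|\la h_k,g\ra|\le\big(C_*t^{-N-2}+C\|\e\|_X^{p_1}\big)\|e^{\mu\la y\ra}g\|_{H^1}.
\end{equation}

\subsection{Control of the error $\e$}

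For $Z\in\Z_k$ we have $\frac d{dt}\la\e_k,Z\ra=\la\e_k,L_k(iZ)\ra+\la ih_k,Z\ra$, and $\e(T)=0$. By \eqref{str} and \eqref{hk}, the last term contributes at most $C_*t^{-N-1}$ after integration on $[t,T]$. By \eqref{jordan}, this bounds $|\la\e_k,Z\ra|$ for $Z=Q_k$ and $Z=i\partial_jQ_k$. One more integration bounds the remaining directions, and we get
\begin{equation}\label{modes}
|\la\e_k,Z\ra|\le C_*N^{-1}t^{-N}\qquad\text{for all }Z\in\Z_k.
\end{equation}

Let $\mathcal N=\|\e\|_{L^2}^2+\sum_k\la\K_k\e_k,\e_k\ra$. This is a $C^1$ function of $t$, by Lemma \ref{number}(a) and because $e^{-\mu\la y\ra}\e_k\in C(H^1)\cap C^1(H^{-1})$. We have
\[
\tfrac12\dot{\mathcal N}=\sum_k\big(\la\e_k,if'(Q_k)\e_k\ra-\la\K_k\e_k,iL_k\e_k\ra\big)+\la\e,ih\ra+\sum_k\la\K_k\e_k,ih_k\ra.
\]
The first sum vanishes by Lemma \ref{number}(b). Thus $|\dot{\mathcal N}|\le C(t^{-N-2}+\|\e\|_X^{p_1})\|\e\|_X$, and \eqref{str} gives $|\mathcal N(t)|\le Ct^{-2N-1}$.

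The balls $|x-\chi_k|\le t^\nu/4$ are disjoint. Restricting $\e_k$ to $|y|\le t^\nu/4$ changes $\la\K_k\e_k,\e_k\ra$ by $o(1)\|\e\|_{L^2}^2$ and $\la\e_k,Z\ra$ by $o(1)\|\e\|_{L^2}$. We apply Lemma \ref{number}(c) to each restriction and add the mass outside the balls. This gives
\[
c_*\|\e\|_{L^2}^2\le\mathcal N+C_*\sum_{k,Z}\la\e_k,Z\ra^2\le(Ct^{-1}+C_*N^{-2})t^{-2N}.
\]
Taking $N$ and then $T_0$ large improves \eqref{boot} by a factor $2$. By continuity, \eqref{boot} holds on $[T_0,T]$.

Finally, $|\frac d{dt}E(U)|\le C\|\E_U\|_{L^2}$ and $E(u)=E(U(T))$, so $|E(u)-E(U(t))|\le Ct^{-N-1}$. On the other hand, $E(U+\e)-E(U)=\|\nabla\e\|_{L^2}^2+O(\|\e\|_X)$. Hence $\|\e\|_{H^1}^2\le Ct^{-N\vartheta}$, and the lemma follows if $N\vartheta>4$. \qed

\section{Forward estimates. Proof of Theorem \ref{T2}}

In this section the $\beta_k$ are constant, and indices run from $0$ to $K$. If $V=0$, the index $0$ is omitted throughout. We may assume $\rho\le1$, and we put
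\[
s=p_1-1,\qquad\kappa=\min\Big(\frac\rho2,\frac s{4(K+3)}\Big),\qquad B=1+\sum_{k\ge1}\|e^{i\beta_k\cdot y}Q_k\|_{H^1}.
\]
Constants depend only on $d,p,V$ and the $\omega_k,\beta_k$.

\subsection{The monotonicity formula}

For $b\in\R^{K+1}$ and $t\ge1$ define
\begin{gather*}
z_k=\beta_k\cdot x-(\omega_k+|\beta_k|^2-b_k)t,\qquad\Phi(t,x,b)=\sqrt t\,\log\sum_ke^{z_k/\sqrt t},\\
\pi_k=\frac{e^{z_k/\sqrt t}}{\sum_je^{z_j/\sqrt t}},\qquad w=\sum_{j\ne k}\pi_j\pi_k.
\end{gather*}
The $\pi_k$ form a partition of unity, and $w$ is concentrated on its interfaces. Direct computation gives
\begin{equation}\label{weights}
\begin{gathered}
\nabla\Phi=\sum_k\pi_k\beta_k,\qquad0\le\Delta\Phi\le Ct^{-1/2}w,\qquad|\Delta^2\Phi|\le Ct^{-3/2},\\
|\nabla\pi_k|\le Ct^{-1/2}\pi_k,\qquad\pi_j\pi_k\le e^{-|z_j-z_k|/\sqrt t}.
\end{gathered}
\end{equation}
At $x=2\beta_kt$ and $b=0$ we have $z_k-z_j=(|\beta_k-\beta_j|^2-\omega_k+\omega_j)t$. By Condition \ref{condS}, there is therefore $r>0$ such that the balls $|x-2\beta_kt|\le2rt$ are disjoint and
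\begin{equation}\label{cell}
1-\pi_k\le Ce^{-c\sqrt t}\qquad\text{if }|x-2\beta_kt|\le2rt\text{ and }|b|\le r.
\end{equation}

Let $m_0=0$ and $m_k=\|Q_k\|_{L^2}^2$. Define $D(t,b)\in\R^{K+1}$ by $D_k=\int\pi_k|u|^2-m_k$. Fix $\tau>0$ so small that $\tau|D|\le r/2$ whenever $\|u\|_{H^1}\le B$. For $a\in\R^{K+1}$ put
\begin{align*}
\mathcal G(t,b)&=\int\sum_k\pi_k\big(|(\nabla-i\beta_k)u|^2+\omega_k|u|^2\big)-V|u|^2-\tfrac2{p+1}|u|^{p+1},\\
\F(t,a,b)&=\mathcal G(t,b)-a\cdot D(t,b)-\tfrac\tau2|D(t,b)|^2.
\end{align*}

\begin{proposition}\label{mono}
Let $T>T_0$ with $T_0$ large, and let $u$ solve \eqref{NLS} with $\|u\|_{H^1}\le B$ on $[T_0,T]$. For every $a^*$ with $|a^*|\le r/4$, there are $a,b^0,b^1$ with $|a-a^*|\le T_0^{-\kappa}$ and $|b^0|,|b^1|\le r$ such that
\[
\F(T,a,b^1)\le\F(T_0,a,b^0)+CT_0^{-2\kappa}.
\]
The constant does not depend on $T$.
\end{proposition}

\begin{proof}
\emph{Step 1. Virial identities.} Let $F(t,b)=\int\Phi|u|^2$. With $\xi=(u,-2i\nabla u)$, the local virial identities read
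\begin{align}
\partial_tF&=\int\partial_t\Phi\,|u|^2+2\nabla\Phi\cdot\Im(\bar u\nabla u),\label{v1}\\
\partial_t^2F&=\int\nabla^2_{t,x}\Phi(\xi,\bar\xi)-\Delta^2\Phi\,|u|^2-\tfrac{2(p-1)}{p+1}\Delta\Phi\,|u|^{p+1}+2\nabla\Phi\cdot\nabla V\,|u|^2.\label{v2}
\end{align}
The derivatives of $\Phi$ are bounded in $x$, so the right sides are defined and continuous for $H^1$ solutions. If $\int\Phi|u|^2$ diverges, we define $F(t,0)$ as a primitive of the right side of \eqref{v1}, and set
\[
F(t,b)=F(t,0)+\int\big(\Phi(t,x,b)-\Phi(t,x,0)\big)|u|^2.
\]
Both identities then remain valid.

The function $(\ell,z)\mapsto\ell\log\sum e^{z_k/\ell}$ is convex for $\ell>0$. Its derivative in $\ell$ is $-\sum\pi_k\log\pi_k\in[0,\log(K+1)]$. Since $z$ is affine in $(t,x)$ and $\ell=\sqrt t$, it follows that
\begin{equation}\label{convex}
\partial_t\Phi=-\sum_k\pi_k(\omega_k+|\beta_k|^2-b_k)+O(t^{-1/2}),\qquad\nabla^2_{t,x}\Phi(\xi,\bar\xi)\ge-Ct^{-3/2}|u|^2.
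\end{equation}
Let $|b|\le r$. For $|x|\le2rt$, \eqref{cell} and $\beta_0=0$ give $|\nabla\Phi|\le Ce^{-c\sqrt t}$. Elsewhere $|\nabla V|\le Ct^{-1-\rho}$. Therefore
\begin{equation}\label{v3}
\partial_t^2F\ge-Ct^{-1-2\kappa}-Ct^{-1/2}\int w|u|^{p+1}.
\end{equation}

\emph{Step 2. Choice of the interfaces.} Let $A=\{a:|a-a^*|\le T_0^{-\kappa}\}\subset\{|a|\le r/2\}$. For $a\in A$ put
\[
G(t,a,b)=F(t,b)-t\,m\cdot b-\frac t{2\tau}|b-a|^2,\qquad\Psi(t,a)=\max_{b\in\R^{K+1}}G(t,a,b).
\]
The maximum is attained because $F$ is Lipschitz in $b$. We have
\[
\nabla_bG=t\Big(D-\frac{b-a}\tau\Big),\qquad\nabla_bD=\sqrt t\int(\operatorname{diag}\pi-\pi\otimes\pi)|u|^2\ge0.
\]
Hence every maximizer satisfies
\begin{equation}\label{contact}
b=a+\tau D(t,b),\qquad|b|\le r,\qquad0\le\tau\nabla_bD(t,b)\le I.
\end{equation}
The trace of $\operatorname{diag}\pi-\pi\otimes\pi$ is $w$. So at a maximizer
\begin{equation}\label{small}
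\int w|u|^2\le Ct^{-1/2}.
\end{equation}

Tile $\R^d$ by unit cubes $\Omega$. By \eqref{weights}, $w$ is comparable on $\Omega$ to a constant $w_\Omega\le1$. Since $p+1-\frac d2(p-1)>s$ and $p+1-s\ge2$, the Gagliardo--Nirenberg inequality and the bound $\|u\|_{H^1}\le B$ give
\[
\int_\Omega|u|^{p+1}\le C\|u\|_{L^2(\Omega)}^s\|u\|_{H^1(\Omega)}^2.
\]
By \eqref{small}, $w_\Omega\|u\|_{L^2(\Omega)}^s\le Ct^{-s/4}w_\Omega^{1-s/2}\le Ct^{-s/4}w_\Omega^{1/2}$. We sum over the cubes and use \eqref{v3}. As $G-F$ is linear in $t$, we find that at every maximizer
\begin{equation}\label{v4}
\partial_t^2G\ge-Ct^{-1-2\kappa}-Ch(t,b),\qquad h(t,b):=t^{-1/2-s/4}\int w^{1/2}\big(|u|^2+|\nabla u|^2\big).
\end{equation}

\emph{Step 3. Choice of $a$.} For $j\ne k$, the function $z_j-z_k$ is affine in $b_j$ with slope $t$. By the last bound in \eqref{weights}, $\int_{|b|\le r}w^{1/2}\,db\le Ct^{-1/2}$ uniformly in $x$. Hence
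\[
\int_{|b|\le r}h(t,b)\,db\le Ct^{-1-s/4}.
\]
Let $H(t,a)$ be the largest value of $h(t,b)$ among the maximizers of $G(t,a,\cdot)$. It is upper semicontinuous, hence measurable.

Fix $t$, and let $\mathcal B$ be the compact set of all maximizers as $a$ ranges over $A$. By \eqref{contact}, the smooth map $\Theta(b)=b-\tau D(t,b)$ sends each maximizer to the corresponding $a$, and $0\le\det\nabla\Theta\le1$ on $\mathcal B$. The area formula gives
\[
\int_AH(t,a)\,da\le\int_A\sum_{b\in\mathcal B\cap\Theta^{-1}(a)}h(t,b)\,da=\int_{\mathcal B}h\,\det\nabla\Theta\,db\le Ct^{-1-s/4}.
\]
By Fubini's theorem there is $a\in A$ such that
\begin{equation}\label{gooda}
\int_{T_0}^TH(t,a)\,dt\le C|A|^{-1}T_0^{-s/4}\le CT_0^{-2\kappa}.
\end{equation}

\emph{Step 4. Convexity in time.} Fix this $a$. The function $\partial_t^2G$ is bounded on $[T_0,T]\times\{|b|\le r\}$, so $\Psi+C_Tt^2$ is convex in $t$ for some $C_T$. Thus $\partial_t^2\Psi$ is a measure with nonnegative singular part, and $\Psi$ has a second order expansion at almost every $t$. At such a time, if $b$ is a maximizer, $G(\cdot,a,b)$ touches $\Psi$ from below. Hence the density of $\partial_t^2\Psi$ is at least $\partial_t^2G(t,a,b)$. By \eqref{v4} and \eqref{gooda},
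\[
\partial_t\Psi(T-,a)\ge\partial_t\Psi(T_0+,a)-CT_0^{-2\kappa}.
\]
Let $b^0$ and $b^1$ be maximizers at times $T_0$ and $T$. Contact from below also gives
\[
\partial_t\Psi(T_0+,a)\ge\partial_tG(T_0,a,b^0),\qquad\partial_t\Psi(T-,a)\le\partial_tG(T,a,b^1).
\]
Finally, by \eqref{v1}, \eqref{convex} and \eqref{contact}, at any maximizer
\[
E(u)-\partial_tG=\mathcal G-b\cdot D+\frac{|b-a|^2}{2\tau}+O(t^{-1/2})=\F+O(t^{-1/2}).
\]
Since $E(u)$ is conserved, the proposition follows.
\end{proof}

\subsection{Coercivity of the functional}

Put $S=\sum_{k\ge1}\int\big(|\nabla Q_k|^2+\omega_kQ_k^2-\frac2{p+1}Q_k^{p+1}\big)$. In the rest of this section $\|\cdot\|$ is the $H^1$ norm.

\begin{lemma}\label{expand}
Let $t$ be large and $|b|\le r$. Let $u=\sum_{k\ge1}R_k+\e$, where $R_k=R[\omega_k,\chi_k,\beta_k,\gamma_k]$, $|\chi_k-2\beta_kt|\le rt$ and $\|\e\|\le1$. Put $\zeta_0=0$ and $\zeta_k=\la\e,R_k\ra$. Then
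\[
D=2\zeta+O(\|\e\|^2+t^{-1}),\qquad\mathcal G=S+\mathcal Q+O(\|\e\|^{p_1+1}+t^{-\rho}),\qquad|\mathcal Q|\le C\|\e\|^2.
\]
If moreover $\e_k(y)=e^{-i\gamma_k-i\beta_k\cdot y}\e(\chi_k+y)$ satisfies
\begin{equation}\label{orth}
\la\e_k,yQ_k\ra=0,\qquad\la\e_k,i\tilde Q_k\ra=0\qquad(1\le k\le K),
\end{equation}
then $\mathcal Q\ge c\|\e\|^2-C|\zeta|^2$.
\end{lemma}

\begin{proof}
By \eqref{cell} and the decay of $Q_k$, replacing $\pi_j$ by $\delta_{jk}$ in a term containing $R_k$ costs $O(e^{-c\sqrt t})$. The interactions between different solitons are equally small. This gives the formula for $D$.

In $\mathcal G$, the terms containing both $V$ and some $R_k$ are $O(t^{-\rho})$. The other terms linear in $\e$ cancel, because $(\nabla-i\beta_k)^2R_k-\omega_kR_k+f(R_k)=0$. Taylor's formula and the Sobolev embedding then give the expansion, with
\[
\mathcal Q=\int\Big(\sum_k\pi_k\big(|(\nabla-i\beta_k)\e|^2+\omega_k|\e|^2\big)-V|\e|^2\Big)-\sum_{k\ge1}\la f'(R_k)\e,\e\ra.
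\]
Put $g_k=\sqrt{\pi_k}\,\e$. We have $|\nabla\sqrt{\pi_k}|\le Ct^{-1/2}$. Also $(1-\pi_0)V$ and $(1-\pi_k)|R_k|^{p-1}$ tend to zero uniformly as $t\to\infty$. Hence, up to $o(1)\|\e\|^2$, the form $\mathcal Q$ equals
\[
\int|\nabla g_0|^2+(\omega_0-V)|g_0|^2+\sum_{k\ge1}\Big(\int|(\nabla-i\beta_k)g_k|^2+\omega_k|g_k|^2-\la f'(R_k)g_k,g_k\ra\Big).
\]
The first integral is at least $c\|g_0\|^2$, since $\omega_0>e_V$ and $V$ is bounded. By \eqref{coer} and \eqref{orth}, the $k$-th term is at least $c\|g_k\|^2-C\zeta_k^2-o(1)\|\e\|^2$. Since $\sum\|g_k\|^2\ge c\|\e\|^2$, the lemma follows.
\end{proof}

\subsection{Control of the error and of the modulation parameters}

Let $\eta_0>0$ be a small constant, and then take $\alpha_0$ small and $T_1$ large. As long as $u(t)$ is close to a sum of distant solitons, the implicit function theorem gives $C^1$ parameters $\chi_k,\gamma_k$ for which $\e=u-R$, with $R=\sum_{k\ge1}R_k$, satisfies \eqref{orth}; see \cite{MM,MMT}. The nondegeneracy it needs is $\la\partial_jQ,y_lQ\ra=-\frac12\delta_{jl}\|Q\|_{L^2}^2$ and $\la Q,\tilde Q\ra\ne0$. Initially $\|\e(T_0)\|+|\chi_k(T_0)-x_k|\le C\alpha$.

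Let $T^*$ be the supremum of the times up to which this decomposition exists and
\begin{equation}\label{boot2}
\|\e(t)\|\le\eta_0,\qquad|\chi_k(t)-2\beta_kt|\le rt.
\end{equation}
Put $\theta_k=\dot\gamma_k-\beta_k\cdot\dot\chi_k+|\beta_k|^2-\omega_k$ and $y_k=x-\chi_k$. On $[T_0,T^*)$,
\[
i\partial_t\e+\Delta\e+V\e+f(R+\e)-f(R)=\sum_{k\ge1}e^{i\gamma_k+i\beta_k\cdot y_k}\big(\theta_kQ_k+i(\dot\chi_k-2\beta_k)\cdot\nabla Q_k\big)(y_k)+O_{L^2}(t^{-\rho}).
\]
Differentiating \eqref{orth} and using the same nondegeneracy, we get
\begin{equation}\label{mod}
|\theta_k|+|\dot\chi_k-2\beta_k|\le C(\|\e\|+t^{-\rho}).
\end{equation}

Fix $T\in(T_0,T^*)$, and write $\e,\zeta$ for the values at time $T$. Apply Proposition \ref{mono} with $a^*=-\Lambda\zeta$, where $\Lambda$ is a large constant. This is allowed if $\Lambda\eta_0$ is small. By Lemma \ref{expand},
\[
\F(T,a,b^1)\ge S+c\|\e\|^2+(2\Lambda-C)|\zeta|^2-C_\Lambda\big(\|\e\|^{p_1+1}+T_0^{-\kappa}\|\e\|+T_0^{-2\kappa}\big),
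\]
where $C$ does not depend on $\Lambda$. Fix $\Lambda\ge C/2$, and then $\eta_0$ so small that $C_\Lambda\eta_0^{p_1-1}\le c/2$. At time $T_0$, Lemma \ref{expand} and the bound $|a|\le C\|\e\|+T_0^{-\kappa}$ give
\[
\F(T_0,a,b^0)\le S+C(\alpha+T_0^{-\kappa})\|\e\|+C(\alpha+T_0^{-\kappa})^2.
\]
Comparing the two bounds by Proposition \ref{mono}, we obtain
\[
\|\e(T)\|\le C(\alpha+T_0^{-\kappa}).
\]
By \eqref{mod}, $|\dot\chi_k-2\beta_k|$ obeys the same bound on $[T_0,T^*)$. Hence
\[
|\chi_k(t)-2\beta_kt|\le\alpha_0T_0+C\alpha+C(\alpha+T_0^{-\kappa})(t-T_0).
\]
For $\alpha_0$ small and $T_1$ large, both inequalities in \eqref{boot2} are improved by a factor $2$. Therefore $T^*=\infty$, and Theorem \ref{T2} is proved. \qed

\section{The conserved form. Proof of Lemma \ref{number}}

By \eqref{coer}, for $C_0$ large the operator $\hat L=L+C_0\sum_{Z\in\Z}\la\cdot,Z\ra Z$ satisfies $\la\hat Lg,g\ra\ge c\|g\|_{H^1}^2$. Write $\hat L=-\Delta+\omega-\mathcal W$. Then $\mathcal W$ is symmetric, and $e^{\mu\la y\ra}\mathcal We^{\mu\la y\ra}$ is bounded on $L^2$ for small $\mu$.

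For $s\in\R$, the Lax--Milgram theorem defines $G_s=(\hat L+is)^{-1}$, and $G_s^*=G_{-s}$. Put $G_s^0=(-\Delta+\omega+is)^{-1}$, so that $G_s-G_s^0=G_s^0\mathcal WG_s$. Testing $(\hat L+is)g=h$ against $g$ and $ig$ gives
\[
\|g\|_{H^1}^2+|s|\,\|g\|_{L^2}^2\le C\|h\|_{L^2}\|g\|_{L^2}.
\]
Hence
\begin{equation}\label{res}
\|G_s\|_{L^2\to L^2}\le C\la s\ra^{-1},\qquad\|G_s\|_{L^2\to H^1}\le C\la s\ra^{-1/2},
\end{equation}
and the same holds for $G_s^0$.

Conjugation by $e^{\pm\mu\la y\ra}$ changes $\hat L$ and $-\Delta$ by operators of norm $O(\mu)$ from $H^1$ to $L^2$. By a Neumann series (the Combes--Thomas argument), \eqref{res} holds for the conjugated resolvents when $\mu$ is small. So $e^{\mu\la y\ra}(G_s-G_s^0)e^{\mu\la y\ra}$ has norm $O(\la s\ra^{-3/2})$ from $L^2$ to $H^1$. The formula
\[
\la\K_0g,g'\ra=\frac1\pi\int_\R\la(G_s-G_s^0)ig,ig'\ra\,ds
\]
therefore defines a symmetric operator satisfying (a). By Plancherel's theorem, $\frac1\pi\int_{-n}^nG_s^0\,ds\to1$ strongly, so
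\begin{equation}\label{pv}
\la(1+\K_0)g,g'\ra=\lim_{n\to\infty}\frac1\pi\int_{-n}^n\la G_sig,ig'\ra\,ds.
\end{equation}

\emph{Positivity.} Since $G_s^0=(1-G_s^0\mathcal W)G_s$, we have
\[
\la G_sh,h\ra=\la\hat LG_sh,G_sh\ra\ge c\|G_sh\|_{H^1}^2\ge c'\|G_s^0h\|_{H^1}^2\ge c''\la G_s^0h,h\ra.
\]
By \eqref{pv}, $\la(1+\K_0)g,g\ra\ge c''\|g\|_{L^2}^2$.

\emph{Invariance.} For $g\in H^2$,
\[
\la G_sig,\hat Lg\ra=\la ig-isG_sig,g\ra=s\la G_sig,ig\ra,
\]
which is odd in $s$. Taking $g'=-i\hat Lg$ in \eqref{pv} gives $\la(1+\K_0)g,i\hat Lg\ra=0$.

\emph{Return to $L$.} The matrix $(\la iZ,Z'\ra)_{Z,Z'\in\Z}$ is invertible, by parity and because $\la\tilde Q,Q\ra$ and $\la\partial_jQ,y_jQ\ra$ are nonzero. So there is a projection $\Pi$ onto $\Z^\perp$ along $\operatorname{span}(i\Z)$. By \eqref{jordan}, $iL$ preserves both subspaces, so it commutes with $\Pi$. Moreover $L=\hat L$ on $\Z^\perp$. Define $\K$ by
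\[
1+\K=\Pi^*(1+\K_0)\Pi.
\]
The operator $1-\Pi$ has finite rank and a smooth, exponentially decaying kernel, so (a) holds. Positivity gives (c), because $\|g-\Pi g\|_{L^2}\le C\sum_Z|\la g,Z\ra|$. For $g\in H^2$,
\[
\la(1+\K)g,iLg\ra=\la(1+\K_0)\Pi g,i\hat L\Pi g\ra=0,\qquad\la g,iLg\ra=-\la g,if'(Q)g\ra.
\]
This gives (b) on $H^2$, and on $H^1$ by density. \qed

\section{Appendix}

\subsubsection*{Proof of Lemma \ref{tools}}

(a) By elliptic regularity, $g$ and its derivatives are bounded. We have $g=(\omega-\Delta)^{-1}(c_\pm Q^{p-1}g+Y)$ with $c_+=p$ and $c_-=1$. The kernel of $(\omega-\Delta)^{-1}$ is locally integrable and $O(e^{-\sqrt\omega|y|})$ at infinity. So for $0<a\le\sqrt\omega$, this operator preserves the class of functions bounded by a polynomial times $e^{-a|y|}$. Each use of the equation raises the decay rate of $g$ by $(p-1)\sqrt\omega$, until it reaches $\sqrt\omega$. The same argument applies to $\partial^\alpha g$, by induction on $|\alpha|$. The lower bound on $Q$ then gives $g\in\Y$.

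(b) In the variable $\log t$, the vector $X=(\delta,t\dot\delta)$ must solve $X'=(\mathbf A+o(1))X+(0,t^2g)$, with a constant matrix $\mathbf A$. Choose $a''\in(a',a)$ such that $\mathbf A+a''$ has no purely imaginary eigenvalue. Then $t^{a''}X$ solves a system with bounded forcing whose matrix tends to a hyperbolic one. By variation of constants and a contraction argument, this system has a bounded solution for large $t$. Thus $|\delta|+t|\dot\delta|=O(t^{-a''})$, and differentiating the equation gives $\delta\in S^{a'}$. \qed

\end{document}
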